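# The finite basis problem for two additions is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether the identities connecting two abelian group operations on a finite set have a finite basis. The same is true for the identities of a finite commutative loop. Thus, Tarski's finite basis problem is undecidable for Mal'tsev algebras and hence for algebras generating congruence modular varieties. The proof turns a finite presentation of a group into a finite loop that is finitely based if and only if the group is trivial.

## 0. Introduction

Klyachko and Menshova [KlMe12] proved that the identities connecting addition modulo $2^n$ and bitwise addition modulo 2 have a finite basis. Let us call any finite set with two abelian group operations sharing a zero an *additive arithmetic*. Their theorem suggests two questions.

1. *Can one tell from the two addition tables whether an additive arithmetic has a finite basis of identities?*
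2. *Can this be done for other algebras close to groups, such as finite loops?*

Theorem 1 answers both questions in the negative. It follows from Theorem 2, which encodes an arbitrary finitely presented group in the identities of an additive arithmetic, or of a finite commutative loop.

Tarski [Tars68] asked whether finite basedness of a finite algebra is algorithmically recognisable. McKenzie [McKe96] proved that it is not, and Willard [Will97] gave another proof. Both proofs simulate Turing machines in semilattices with additional operations.

Groups, rings and loops are algebras of a different kind. They are *Mal'tsev algebras*, i.e. they have a term $t$ with $t(x,y,y)=t(y,y,x)=x$, and so they generate congruence modular varieties. The classical positive results belong to the congruence modular setting. A finite basis exists for finite groups [OaPo64], finite associative and Lie rings ([Kruse73], [Lvov73], [BaOl75]), and nilpotent loops of prime power order [VaLe83]. It also exists for finite algebras generating congruence distributive varieties [Bake77] or residually small congruence modular varieties [McKe87]. On the negative side, there are nonfinitely based finite nonassociative rings ([Poli76], [Isae89]), loops [VaLe79] and pointed groups [Brya82]. See [Dren26] for a recent survey. To our knowledge, Tarski's problem has remained open for loops, for Mal'tsev algebras, and for congruence modular varieties.

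Our proof does not use McKenzie's theorem. It relies on the Adian–Rabin theorem and on linear algebra over the two-element field.

**Notation.** All algebras have finitely many operations. A *space* is a vector space over $\mathbb F_2$. The dual of a space $B$ is $B^*$, and $\langle p,q\rangle$ is the span of vectors $p$ and $q$. For $x\in B$ and $E\subseteq B^*$, we write $x\perp E$ if all elements of $E$ vanish at $x$. Maps are composed from right to left. The sign $\oplus$ denotes the direct sum; the two operations of an additive arithmetic are $+$ and $\boxplus$.

## 1. Definitions and results

Let $A$ be a finite algebra. We denote by $\operatorname{var}A$ the variety generated by $A$, and by $\operatorname{var}_nA$ the variety defined by the identities of $A$ in at most $n$ variables. By Birkhoff's theorem [Birk35], each $\operatorname{var}_nA$ has a finite basis of identities. The algebra $A$ is

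- *finitely based* if $\operatorname{var}_nA=\operatorname{var}A$ for some $n$;
- *finitely based among finite algebras* if, for some $n$, all finite algebras in $\operatorname{var}_nA$ lie in $\operatorname{var}A$;
- *inherently nonfinitely based* if each $\operatorname{var}_nA$ contains an infinite finitely generated algebra.

In the last case, no finite algebra whose variety contains $A$ is finitely based.

Two algebras on the same set are *rationally equivalent* if the operations of each are terms in the operations of the other. For large $n$, such an equivalence extends to their varieties $\operatorname{var}_n$, so it preserves the three properties above.

A *loop* is a set with a binary operation that has an identity element and bijective left and right translations. In a finite loop, the divisions are terms in the multiplication, so it does not matter whether they are included in the signature.

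**Theorem 1.** *No algorithm decides whether a given additive arithmetic is finitely based. No algorithm decides whether a given finite commutative loop is finitely based. Both problems remain undecidable when the input is promised to be either finitely based or inherently nonfinitely based.*

**Theorem 2.** *There is an algorithm that, given a finite presentation of a group $G$, constructs an additive arithmetic $K_G$ and a commutative loop rationally equivalent to it, such that*

1) *$K_G$ is finitely based if and only if $G$ is trivial;*
2) *$K_G$ is finitely based among finite algebras if and only if $G$ has no nontrivial finite quotients;*
3) *if $G$ is infinite, then $K_G$ is inherently nonfinitely based.*

*Both additive groups of $K_G$ are isomorphic to the direct product of an elementary abelian 2-group and a group of prime order. The loop has a normal subloop of prime index that is an elementary abelian 2-group.*

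**Example 1.** Higman's group
$$
\langle a_1,a_2,a_3,a_4\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^2,\ i\in\mathbb Z/4\mathbb Z\rangle
$$
is infinite and has no nontrivial finite quotients [Higm51]. Applying Theorem 2 to it, we obtain the following fact.

**Corollary 1.** *Some finite commutative loop is finitely based among finite algebras and yet inherently nonfinitely based.*

Eilenberg and Schützenberger [EiSc76] asked whether finite basedness among finite algebras implies finite basedness (see also [ShWi]). For loops, therefore, it does not.

Bridson and Wilton [BrWi15] proved that no algorithm decides whether a finitely presented group has a nontrivial finite quotient. So Theorem 2 has one more consequence.

**Corollary 2.** *No algorithm decides whether a finite commutative loop is finitely based among finite algebras.*

The main construction is easier to describe with many operations. An *expanded space* is an algebra $(C;+,f_1,\dots,f_s)$, where $(C;+)$ is a space and the $f_i$ are unary operations, not necessarily linear, with $f_i(0)=0$.

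**Theorem 3.** *There is an algorithm that, given a finite presentation of a group $G$, constructs a finite nonzero expanded space $A_G$ with properties 1)–3) of Theorem 2.*

The identities of $A_G$ have a basis consisting of a finite set and one infinite series. The series says that an arbitrarily long product of commuting operators vanishes when placed between two fixed operators. Series of this general shape are a familiar source of nonfinitely based rings (cf. [Poli76], [Isae89]). The new point is that the finite set forces any violation of the series to produce a nontrivial representation of $G$.

Section 2 contains the proof of Theorem 3. In Section 3, we pack all operations of an expanded space into two additions and deduce Theorems 2 and 1.

## 2. Proof of Theorem 3

Take the inverses of the generators and the initial segments of the relators as additional generators. This gives, effectively, a presentation of $G$ *as a monoid* with generators $g_1,\dots,g_m$ and relations
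$$
g_ig_j=g_k,\qquad (i,j,k)\in I,
$$
where $1\le i,j\le m$, $0\le k\le m$, and $g_0=1$. In characteristic two, the substitution $g_i=1+h_i$ turns these relations into
$$
h_ih_j=h_i+h_j+h_k,\qquad (i,j,k)\in I,\qquad\text{where } h_0=0. \tag{1}
$$
Thus, endomorphisms $h_1,\dots,h_m$ of a space satisfy (1) if and only if $g_i\mapsto 1+h_i$ defines a linear representation of $G$.

Let $B$ and $W$ be spaces. A family $F(x)$, $x\in B$, of linear operators on $W$ is a *sieve of rank $r$* if it satisfies the identities
$$
\begin{gathered}
F(x)F(y)=F(y)F(x),\quad F(x)^2=F(x),\quad F(0)=1,\quad F(x)F(y)F(x+y)=F(x)F(y),\\
\prod_{\varnothing\ne J\subseteq\{0,\dots,r\}}\Big(1+F\Big(\sum_{j\in J}x_j\Big)\Big)=0.
\end{gathered}\tag{2}
$$

**Lemma 1.** *Let $B$ be finite-dimensional. A family $F$ is a sieve of rank $r$ if and only if $W=\bigoplus_E W_E$, where $E$ runs over the subspaces of $B^*$ of dimension at most $r$, and $F(x)$ acts on $W_E$ as $1$ if $x\perp E$ and as $0$ otherwise. In this case, the projections onto the $W_E$ and the products of operators $F(x)$ have the same linear span.*

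**Proof.** Finitely many commuting idempotents split $W$ into their joint eigenspaces. The projections onto these eigenspaces are products of operators $F(x)$ and $1+F(x)$. On a nonzero joint eigenspace, the third and fourth identities say that $\{x\mid F(x)=1\}$ is a subspace of $B$. The last identity says that any $r+1$ vectors are linearly dependent modulo this subspace. Such subspaces are exactly the annihilators of the subspaces $E\subseteq B^*$ with $\dim E\le r$. ∎

A *system* consists of

- five spaces $B,Z,U,X,Y$;
- sieves indexed by $B$: a sieve $Q$ of rank 2 on $U$, a sieve $T$ of rank 1 on $X$, and sieves $T_1,T_2$ of rank 1 on $Y$ such that $T_1(x)T_2(y)=T_2(y)T_1(x)$;
- linear maps
$$
\iota\colon Z\to U,\quad \delta\colon U\to X,\quad \kappa\colon U\to Y,\quad \lambda\colon X\to Y,\quad \alpha_i\colon X\to Z,\quad \beta_i\colon Y\to X\qquad(1\le i\le m).
$$

We put $\alpha_0=0$ and require that
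$$
\delta Q(x)=T(x)\delta,\quad \kappa Q(x)=T_1(x)T_2(x)\kappa,\quad \lambda T(x)=T_2(x)\lambda,\quad \beta_iT_1(x)=T(x)\beta_i, \tag{3}
$$
$$
\kappa\iota=\lambda\delta\iota,\qquad \beta_i\lambda=\delta\iota\alpha_i,\qquad \alpha_i\beta_j\kappa=(\alpha_i+\alpha_j+\alpha_k)\delta\quad\text{for }(i,j,k)\in I. \tag{4}
$$
The example behind these axioms appears in the proof of Lemma 3. A system is *acyclic* if, for all $n\ge1$,
$$
\alpha_iT(x_1)\cdots T(x_n)\delta\iota=0\qquad(1\le i\le m,\ \ x_1,\dots,x_n\in B). \tag{$5_n$}
$$
Since $T(0)=1$, condition $(5_{n+1})$ implies $(5_n)$.

We regard a system as an expanded space on $B\oplus M$, where $M=Z\oplus U\oplus X\oplus Y$. Its unary operations are the projections $v\mapsto v_B,\dots,v\mapsto v_Y$ onto the five summands, the linear maps above extended by zero to the other summands, and the four maps
$$
v\mapsto Q(v_B)v_U,\qquad v\mapsto T(v_B)v_X,\qquad v\mapsto T_1(v_B)v_Y,\qquad v\mapsto T_2(v_B)v_Y.
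$$
All requirements on these operations are identities:

- the projections are additive orthogonal idempotents with sum 1;
- each of the other operations depends only on the indicated components, takes values in the indicated summand, and is additive in $v_M$ for fixed $v_B$;
- the sieves $T_1$ and $T_2$ commute, and (2), (3), (4) hold.

Hence, **systems form a variety defined by a finite set $\Sigma$ of identities**. Acyclic systems form the subvariety defined by $\Sigma$ and all the $(5_n)$.

Given a linear map $B'\to B$, we can replace $B$ by $B'$ and compose the sieves with this map. The result is a system with the same $M$, and it is acyclic if the original system is. We call this a *change of base*. It allows us to assume that any given $x_1,\dots,x_n$ form a basis of $B$.

Suppose now that $B$ is finite-dimensional, and put $V=B^*$. Over $\mathbb F_2$, the map $p\mapsto\langle p\rangle$ is a bijection from $V$ onto the set of its subspaces of dimension at most one. So Lemma 1 gives
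$$
U=\bigoplus_{E\subseteq V,\ \dim E\le2}U_E,\qquad X=\bigoplus_{p\in V}X_p,\qquad Y=\bigoplus_{p,q\in V}Y_{pq},
$$
where the indices $p$ and $q$ of $Y_{pq}$ correspond to $T_1$ and $T_2$, respectively. Relations (3) say exactly that our linear maps have no nonzero blocks except
$$
\begin{gathered}
\iota_E\colon Z\to U_E,\qquad \delta_p\colon U_{\langle p\rangle}\to X_p,\qquad \kappa_{pq}\colon U_{\langle p,q\rangle}\to Y_{pq},\\
\lambda_{pq}\colon X_q\to Y_{pq},\qquad \beta_{i,pq}\colon Y_{pq}\to X_p,\qquad \alpha_{i,p}\colon X_p\to Z.
\end{gathered}\tag{6}
$$
Put $\theta_p=\delta_p\iota_{\langle p\rangle}$. Written block by block, relations (4) become
$$
\kappa_{pq}\iota_{\langle p,q\rangle}=\lambda_{pq}\theta_q,\qquad \beta_{i,pq}\lambda_{pq}=\theta_p\alpha_{i,q}, \tag{7}
$$
$$
\sum_{(p,q):\,\langle p,q\rangle=E}\alpha_{i,p}\beta_{j,pq}\kappa_{pq}=\sum_{p:\,\langle p\rangle=E}(\alpha_{i,p}+\alpha_{j,p}+\alpha_{k,p})\delta_p
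\qquad\big(\dim E\le2,\ (i,j,k)\in I\big). \tag{8}
$$
By the last assertion of Lemma 1, acyclicity is equivalent to
$$
\alpha_{i,p}\theta_p=0\qquad\text{for all } i \text{ and } p. \tag{9}
$$
Note that the two relations (7) imply
$$
\alpha_{i,p}\beta_{j,pq}\kappa_{pq}\iota_{\langle p,q\rangle}=(\alpha_{i,p}\theta_p)(\alpha_{j,q}\theta_q). \tag{10}
$$

**Lemma 2.** *If $G$ is trivial, then every system is acyclic. If $G$ has no nontrivial finite quotients, then every finite system is acyclic.*

**Proof.** In both cases, every linear representation of $G$ on $Z$ is trivial. Therefore, the only solution of (1) in $\operatorname{End}Z$ is zero.

By a change of base, we may assume that $B$ is finite-dimensional. Put $h_i(p)=\alpha_{i,p}\theta_p\in\operatorname{End}Z$. Multiplying (8) on the right by $\iota_E$ and using (10), we obtain
$$
\sum_{(p,q):\,\langle p,q\rangle=E}h_i(p)h_j(q)=\sum_{p:\,\langle p\rangle=E}\big(h_i(p)+h_j(p)+h_k(p)\big).
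$$
For $E=0$, this says that the $h_i(0)$ satisfy (1). Hence they vanish. For $E=\langle p\rangle\ne0$, the left-hand side is
$$
h_i(p)h_j(p)+h_i(p)h_j(0)+h_i(0)h_j(p)=h_i(p)h_j(p).
$$
So the $h_i(p)$ also satisfy (1) and vanish. This is (9). ∎

**Lemma 3.** *For each nontrivial quotient $H$ of $G$ and each $n\ge1$, there is a system $S(H,n)$ that satisfies $(5_n)$ but not $(5_{n+1})$. If $H$ is finite, this system is finite. If $H$ is infinite, it has an infinite finitely generated subalgebra.*

**Proof.** Let $\dim B=n+1$ and $V=B^*$. Let $Z$ be the group algebra $\mathbb F_2[H]$, and let $h_i$ be the left multiplication by $1+g_i$ on $Z$. These operators satisfy (1), and at least one of them is nonzero.

Let $X$, $Y$ and $U$ be the spaces of all $Z$-valued functions on $V$, on $V\times V$, and on the set of subspaces $E\subseteq V$ with $\dim E\le 2$, respectively. The operators $T(x)$, $T_1(x)$, $T_2(x)$ and $Q(x)$ multiply functions $f(p)$, $f(p,q)$, $f(p,q)$ and $u(E)$ by the indicators of the conditions $p(x)=0$, $p(x)=0$, $q(x)=0$ and $x\perp E$, respectively. Put
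$$
(\iota z)(E)=z,\qquad (\delta u)(p)=u(\langle p\rangle),\qquad (\kappa u)(p,q)=u(\langle p,q\rangle),\qquad (\lambda f)(p,q)=f(q),
$$
$$
\alpha_if=h_i\sum_{p\in V}f(p),\qquad (\beta_if)(p)=h_i\sum_{q\in V}f(p,q).
$$
Relations (2) hold by Lemma 1. Relations (3) and the first two relations (4) are immediate.

A space of dimension $0$, $1$ or $2$ is spanned by exactly $1$, $3$ or $6$ ordered pairs of vectors, and by exactly $1$, $1$ or $0$ single vectors. These numbers agree modulo 2. Therefore,
$$
\alpha_i\beta_j\kappa u=h_ih_j\sum_{p,q}u(\langle p,q\rangle)=(h_i+h_j+h_k)\sum_pu(\langle p\rangle)=(\alpha_i+\alpha_j+\alpha_k)\delta u,
$$
and we have a system. It is finite if $H$ is finite.

In this system,
$$
\alpha_iT(x_1)\cdots T(x_t)\delta\iota=\big|\{p\in V\mid p(x_1)=\dots=p(x_t)=0\}\big|\cdot h_i.
$$
For $t=n$, the coefficient is the order of a nonzero subspace of $V$. It is even, so $(5_n)$ holds. If $x_1,\dots,x_{n+1}$ is a basis of $B$, the coefficient is 1, so $(5_{n+1})$ fails. The same formula shows that the subalgebra generated by this basis and $1\in Z$ meets $Z$ in a subspace invariant under all $h_i$. Hence this subalgebra contains $H$. ∎

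It remains to show that the variety of acyclic systems is generated by one finite system, whatever the group $G$ is.

For a finite-dimensional space $V$, let $\Gamma(V)$ be the directed graph whose vertices are the symbols $Z,U_E,X_p,Y_{pq}$ and whose arrows are the symbols (6). Let $R(V)$ be the quotient of the path algebra of $\Gamma(V)$ over $\mathbb F_2$ by relations (7), (8), (9). Vertices are regarded as paths of length zero. By the discussion above, acyclic systems with $B=V^*$ are the same thing as left $R(V)$-modules $M$.

The *supports* of the vertices $Z$, $U_E$, $X_p$, $Y_{pq}$ are the subspaces $0$, $E$, $\langle p\rangle$, $\langle p,q\rangle$ of $V$. The *support* of a path is the sum of the supports of all its vertices, including the endpoints. For any subspace $E\subseteq V$, let $R(V)_E$ be the span in $R(V)$ of the paths with support $E$.

**Lemma 4.** *We have $R(V)=\bigoplus_ER(V)_E$, and $R(V)_E=0$ if $\dim E>5$. All paths with more than seven arrows vanish in $R(V)$.*

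**Proof.** In each defining relation, all paths have the same support: it is $\langle p,q\rangle$ in (7), $E$ in (8), and $\langle p\rangle$ in (9). This remains true when a relation is multiplied by paths on both sides. Hence the sum is direct.

Consider a path that is nonzero in $R(V)$. The only arrows leaving $Y_{pq}$ are the $\beta_{i,pq}$. So each arrow $\lambda_{pq}$ that is not the last arrow of the path can be eliminated by the second relation (7). This preserves the support and does not shorten the path. Thus, we may assume that a $\lambda$-arrow occurs only at the end, if at all.

Remove this final $\lambda$-arrow, if there is one. The visits of the remaining path to $Z$ cut its other vertices into runs. Each run is a segment of
$$
U_{\langle p\rangle}\to X_p\qquad\text{or}\qquad U_{\langle p,q\rangle}\to Y_{pq}\to X_p .
$$
A subpath between two consecutive visits to $Z$ vanishes by (9) and (10). Hence $Z$ is visited at most once, and there are at most two runs. Each run has at most three vertices and support of dimension at most two. The removed arrow adds one vertex and at most one dimension. In total, the path has at most eight vertices and support of dimension at most five. ∎

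Let $A_G$ be the acyclic system with $V=\mathbb F_2^5$, $B=V^*$, and $M=R(V)$, the left regular module. By Lemma 4, $R(V)$ is the quotient, by explicit relations, of the finite algebra obtained from the path algebra by killing all paths with eight arrows. Thus, $A_G$ is finite and can be computed from the presentation of $G$.

**Lemma 5.** *The variety $\operatorname{var}A_G$ consists of all acyclic systems.*

**Proof.** We must show that every identity $t(v_1,\dots,v_n)=0$ of $A_G$ holds in every acyclic system. We may assume that $n\ge5$. Write $v_s=x_s+w_s$ with $x_s\in B$ and $w_s\in M$. By induction on the term $t$, we have, in all systems,
$$
t=l(x_1,\dots,x_n)+r_1w_1+\dots+r_nw_n.
$$
Here $l$ is a linear form, and each $r_s$ is a noncommutative polynomial in

- the projections onto $Z,U,X,Y$;
- the maps $\iota,\delta,\kappa,\lambda,\alpha_i,\beta_i$;
- the operators $Q(y),T(y),T_1(y),T_2(y)$, where $y$ runs over the linear forms in $x_1,\dots,x_n$.

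All these maps are extended by zero to operators on $M$. Since $t=0$ holds in $A_G$, the form $l$ is zero, and each $r_s$ vanishes in $A_G$ for all values of $x_1,\dots,x_n$.

Suppose that $r=r_s$ does not vanish in some acyclic system at some $x_1,\dots,x_n$. By a change of base, we may assume that these elements form a basis of $B$. Put $V=B^*$. Each linear map is the sum of its blocks, and each projection or sieve operator is a sum of vertices. So $r$ defines an element $\rho\in R(V)$. This element acts nontrivially on $M$, hence $\rho\ne0$.

By Lemma 4, $\rho$ has a nonzero component in $R(V)_{E_0}$ for some $E_0$ with $\dim E_0\le5$. Choose a five-dimensional subspace $E$ with $E_0\subseteq E\subseteq V$. The graph $\Gamma(E)$ is the full subgraph of $\Gamma(V)$ on the vertices whose supports lie in $E$. The defining relations of $R(E)$ are exactly those defining relations of $R(V)$ whose supports lie in $E$. Therefore, killing all other vertices gives a homomorphism $\pi\colon R(V)\to R(E)$, and the inclusion of graphs gives a linear map $R(E)\to R(V)$. Their composite is the projection of $R(V)$ onto $\bigoplus_{E'\subseteq E}R(V)_{E'}$. Hence $\pi(\rho)\ne0$.

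But $\pi(\rho)$ is the element of $R(E)$ defined by $r$ at the restrictions $x_1|_E,\dots,x_n|_E\in E^*$. It acts nontrivially on the regular module $R(E)$. So $r$ does not vanish in $A_G$, a contradiction. ∎

**Proof of Theorem 3.** By Lemma 5, the set $\Sigma$ together with all the $(5_n)$ is a basis of identities of $A_G$. The "if" parts of 1) and 2) now follow from Lemma 2.

Fix $s$. The variety $\operatorname{var}_sA_G$ has a finite basis, which follows from $\Sigma$ and a single $(5_n)$. By Lemma 3, for every nontrivial quotient $H$ of $G$,
$$
S(H,n)\in\operatorname{var}_sA_G\setminus\operatorname{var}A_G .
$$
Taking $H=G$ proves assertion 3) and the "only if" part of 1). Taking $H$ finite proves the "only if" part of 2). ∎

## 3. Proof of Theorems 2 and 1

Fix a signature $(+,f_1,\dots,f_s)$ of expanded spaces and a prime $\ell>4s+6$. For an expanded space $C$, let $f_0$ be the identity map, and consider the following permutations of $C^2$:
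$$
\omega(x,y)=(y,\,x+y),\qquad \varphi_i(x,y)=(x,\,y+f_i(x))\qquad(0\le i\le s).
$$
This is a form of the standard matrix square of an algebra; the $\varphi_i$ are the Feistel maps of cryptography. The linear maps $\omega$ and $\varphi_0$ generate the matrix ring $M_2(\mathbb F_2)$, so the matrix units $e_{ab}$ are terms in $+,\omega,\varphi_0$. We have
$$
\omega^2+\omega+1=0,\qquad \varphi_i=1+e_{22}\varphi_ie_{11},\qquad e_{12}\varphi_i(x,0)=(f_i(x),0). \tag{11}
$$
For $c\in\mathbb Z_\ell=\mathbb Z/\ell\mathbb Z$, define permutations $\sigma_c$ of $C^2$ by
$$
\sigma_1=\omega,\qquad \sigma_2=\omega^2,\qquad \sigma_{2i+3}=\varphi_i\quad(0\le i\le s),\qquad \sigma_c=1\ \text{ for all other }c.
$$
Let $K(C)$ be the abelian group $C^2\times\mathbb Z_\ell$ with one additional unary operation
$$
\sigma(g,c)=(\sigma_cg,\,c).
$$
Note that $\sigma^6=1$ and $\sigma_c(0)=0$. The components $(g,0)$ and $(0,c)$ of an element are integer multiples of it. We may therefore write terms in variables $g,h,\dots\in C^2$ and $c,d,\dots\in\mathbb Z_\ell$.

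Put $D_c=1+\sigma_c$ and define the terms
$$
\varepsilon_1(c)=D_cD_{2c},\qquad \varepsilon_k(c)=\varepsilon_1(k^{-1}c)\quad(0\ne k\in\mathbb Z_\ell),\qquad \varepsilon_0(c)=1+\sum_{k\ne0}\varepsilon_k(c).
$$
Then
$$
\varepsilon_k(c)\ \text{ is the identity map of }C^2\text{ if }c=k,\text{ and is zero otherwise}. \tag{12}
$$
Indeed, $D_1D_2=\omega^2\omega=1$. If $c\ne1$ and $D_c\ne0$, then $2\le c\le2s+3$. So $2c$ is an even number between $4$ and $\ell-1$, and $D_{2c}=0$.

**Lemma 6.** *For finite $C$, the algebra $K(C)$ is rationally equivalent to an additive arithmetic with isomorphic additive groups. It is also rationally equivalent to a commutative loop in which the group $C^2\times0$ is a normal subloop of index $\ell$.*

**Proof.** Put $v\boxplus w=\sigma^{-1}(\sigma v+\sigma w)$. This is a term of $K(C)$. It is an abelian group operation isomorphic to $+$, with the same zero. Conversely, $(g,0)\boxplus(0,c)=\sigma^{-1}(g,c)$. So $\sigma^{-1}$, and hence $\sigma$, is a term in $+$ and $\boxplus$.

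Now put
$$
(g,c)\circ(h,d)=\big(g+h+\varepsilon_0(c)D_dg+\varepsilon_0(d)D_ch,\ \ c+d\big).
$$
The first coordinate is $\sigma_dg+h$ if $c=0$, is $g+\sigma_ch$ if $d=0$, and is $g+h$ otherwise. For fixed $c$ and $d$, it is a bijective function of each of $g$ and $h$. So $\circ$ is a commutative loop operation with identity element $(0,0)$. The projection onto $\mathbb Z_\ell$ is a homomorphism whose kernel is the group $C^2\times 0$.

Conversely, $(g,c)\circ(g,c)=(0,2c)$, and $\circ$ coincides with $+$ on $0\times\mathbb Z_\ell$. Hence $(0,c)$ and $(0,-c)$ are $\circ$-terms in $(g,c)$. So are
$$
(g,0)=(g,c)\circ(0,-c)\qquad\text{and}\qquad \sigma(g,c)=(g,0)\circ(0,c).
$$
Finally,
$$
(g,c)+(h,d)=\sigma^5\Big(\big((g,0)\circ(h,0)\big)\circ\big((0,c)\circ(0,d)\big)\Big).\qquad∎
$$

**Lemma 7.** *Let $A$ be a finite nonzero expanded space, and let $C$ be an expanded space of the same signature.*

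a) *If $C\in\operatorname{var}_{2n}A$, then $K(C)\in\operatorname{var}_nK(A)$.*

b) *If $K(C)\in\operatorname{var}_{n+1}K(A)$, then $C\in\operatorname{var}_nA$.*

c) *Every finitely generated algebra $N\in\operatorname{var}_3K(A)$ is a subdirect product of algebras each of which lies in $\operatorname{var}K(A)$ or is isomorphic to $K(C')$ for some expanded space $C'$.*

**Proof.** a) Take a term in $n$ variables and fix their $\mathbb Z_\ell$-coordinates. Then the $\mathbb Z_\ell$-coordinate of its value is fixed. The other two coordinates are terms, independent of $C$, in the remaining $2n$ coordinates of the variables. So an $n$-variable identity of $K(A)$ amounts to a set of $2n$-variable identities of $A$.

b) Let $t(g_1,\dots,g_n)=0$ be an identity of $(A^2;+,\sigma_0,\dots,\sigma_{\ell-1})$. Let $t^c$ be obtained from $t$ by replacing each $\sigma_k$ with $\sigma_{kc}$, where $c$ is a new variable. By (12), the algebra $K(A)$ satisfies
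$$
\varepsilon_1(c)\,t^c(g_1,\dots,g_n)=0. \tag{13}
$$
So does $K(C)$. Putting $c=1$, we see that $C^2$ satisfies $t=0$. By the last formula in (11), every $n$-variable identity of $A$ translates into an $n$-variable identity of $A^2$, evaluated on the elements $e_{11}g_1,\dots,e_{11}g_n$. Its validity in $C^2$ means that $C$ satisfies the original identity.

c) Every relation used below holds in $K(A)$ and involves at most three variables, so it holds in $N$.

The group $(N;+)$ is abelian of exponent dividing $2\ell$. Thus $N=W\times P$, where $2W=0$ and $\ell P=0$. The operation $\sigma$ has the form $\sigma(g,c)=(\sigma_cg,c)$ for some maps $\sigma_c\colon W\to W$, $c\in P$, with $\sigma_c(0)=0$ and $\sigma_0=1$. The group $P$, with trivial $\sigma$, is a homomorphic image of $N$. Therefore, it is finite. It is a direct power of the subalgebra $0\times\mathbb Z_\ell$ of $K(A)$, and so lies in $\operatorname{var}K(A)$.

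By (12), the maps $\varepsilon_k(c)$ of $W$ are additive and commute with each other and with all $\sigma_d$. For fixed $c$, they are orthogonal idempotents with sum 1. Moreover,
$$
\varepsilon_k(c)\varepsilon_{k'}(d)\varepsilon_{k+k'}(c+d)=\varepsilon_k(c)\varepsilon_{k'}(d),\qquad \varepsilon_0(c-d)\sigma_c=\varepsilon_0(c-d)\sigma_d. \tag{14}
$$
For a function $\chi\colon P\to\mathbb Z_\ell$, put $\pi_\chi=\prod_{c\in P}\varepsilon_{\chi(c)}(c)$ and $W_\chi=\pi_\chi W$. The $\pi_\chi$ are orthogonal idempotents with sum 1, and they commute with all $\sigma_d$. By (14), $\pi_\chi=0$ unless $\chi$ is a homomorphism, and the restriction of $\sigma_c$ to $W_\chi$ depends only on $\chi(c)$. Hence, for each homomorphism $\chi$, the map
$$
(g,c)\mapsto(\pi_\chi g,\chi(c))
$$
is a homomorphism of $N$ onto an algebra $N_\chi=W_\chi\times\chi(P)$. Together with $N\to P$, these homomorphisms separate the elements of $N$.

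The algebra $N_0$ is a space with trivial $\sigma$. It lies in the variety generated by the subalgebra $A^2\times0$ of $K(A)$.

Let $\chi\ne0$. Then $N_\chi=W_\chi\times\mathbb Z_\ell$, and in this algebra $\varepsilon_1(1)$ is the identity map of $W_\chi$. By (13), $(W_\chi;+,\sigma_0,\dots,\sigma_{\ell-1})$ satisfies all two-variable identities of $A^2$. In particular, $\sigma_1$ and $\sigma_3$ make $W_\chi$ a unital $M_2(\mathbb F_2)$-module. So $W_\chi=(C')^2$ for the space $C'=e_{11}W_\chi$, with $\sigma_1=\omega$ and $\sigma_3=\varphi_0$. The second formula in (11) shows that
$$
\sigma_{2i+3}(x,y)=(x,\,y+f_i(x))
$$
for some maps $f_i\colon C'\to C'$ fixing zero. Finally, $\sigma_2=\sigma_1^2$ and the remaining $\sigma_k$ are trivial, since this holds in $A^2$. Thus, $N_\chi\cong K(C')$. ∎

**Proof of Theorem 2.** Let $A=A_G$, and let $K_G$ be the additive arithmetic obtained from $K(A)$ in Lemma 6. By that lemma, it suffices to transfer properties 1)–3) from $A$ to $K(A)$. Parts a) and b) of Lemma 7 show that
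$$
C\in\operatorname{var}A\iff K(C)\in\operatorname{var}K(A).
$$

Suppose that $\operatorname{var}_nA=\operatorname{var}A$, where $n\ge2$, and let $N\in\operatorname{var}_{n+1}K(A)$ be finitely generated. For each subdirect factor $K(C')$ given by Lemma 7c), part b) yields $C'\in\operatorname{var}_nA=\operatorname{var}A$. Hence all the factors, and $N$ itself, lie in $\operatorname{var}K(A)$. So $K(A)$ is finitely based. If $N$ is finite, then every $C'$ is finite. The same argument therefore transfers finite basedness among finite algebras.

Conversely, let $n\ge2$ and $C\in\operatorname{var}_{2n}A\setminus\operatorname{var}A$. Then $K(C)\in\operatorname{var}_nK(A)\setminus\operatorname{var}K(A)$, and $K(C)$ is finite if $C$ is. This completes the proof of 1) and 2).

Finally, let $C\in\operatorname{var}_{2n}A$ be infinite and generated by $x_1,\dots,x_t$. Consider the subalgebra of $K(C)$ generated by $(0,1)$ and the elements $((x_j,0),0)$. Its intersection with $C^2\times0$ is closed under addition and all the $\sigma_k$. By (11), it contains $((x,0),0)$ for every $x\in C$. So $\operatorname{var}_nK(A)$ contains an infinite finitely generated algebra, which proves 3). ∎

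For Theorem 1, we need the following classical result.

**Theorem** (Adian [Adia55], Rabin [Rabi58]). *No algorithm decides from a finite presentation whether the group it defines is trivial.*

**Proof of Theorem 1.** Given a finite presentation of $G$, apply Theorem 2 to the free product $G*G$. If $G$ is trivial, the resulting additive arithmetic and commutative loop are finitely based. Otherwise, $G*G$ is infinite, and they are inherently nonfinitely based. An algorithm distinguishing these two cases would decide whether $G$ is trivial. ∎

**Remark.** For a sieve of rank one, the operator $1+T(x)$ depends linearly on $x$, whereas $1+Q(x)$ is quadratic. So systems are not algebras with multilinear operations, and our argument does not settle Tarski's problem for finite nonassociative rings.
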